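\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\CLE}{\mathrm{CLE}}
\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\CR}{\mathrm{CR}}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Hp}{\mathbb H}
\newcommand{\nn}{\mathbf n}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sE}{\mathsf E}
\newcommand{\sK}{\mathsf K}
\newcommand{\sM}{\mathsf M}
\newcommand{\sP}{\mathsf P}
\newcommand{\sR}{\mathsf R}
\newcommand{\sV}{\mathsf V}
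\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\step}[2]{\smallskip\noindent\emph{Step #1. #2.}}

\begin{document}

\title[Analyticity of CLE in $\kappa$]{Analyticity of the conformal loop ensemble in $\kappa$:\\ continuation from simple to non-simple loops}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the finite-point distributions of the nested conformal loop ensemble $\CLE_\kappa$ are real-analytic in $\kappa$ on all of $(8/3,8)$, including at $\kappa=4$, where the loops begin to touch. These distributions record how many loops surround each subset of a finite set of points, together with the conformal radii of the loops that isolate the points. The domain may be simply connected or the whole plane. In this sense non-simple CLE is the analytic continuation of simple CLE, as is assumed in the Coulomb gas and bootstrap treatments of loop models. In particular, Brownian loop soup cluster probabilities have convergent expansions in $\sqrt{1-\mathsf c}$ at the critical intensity $\mathsf c=1$, and changing the sign of the square root turns $\CLE_\kappa$ into $\CLE_{16/\kappa}$.
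\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview}

The \emph{conformal loop ensembles} $\CLE_\kappa$, $\kappa\in(8/3,8)$, are the conjectured scaling limits of the critical loop $O(n)$ models \cite{She,SW}. They come in two phases. For $\kappa\le4$ the loops are simple and disjoint, and they are the outer boundaries of Brownian loop soup clusters. For $\kappa>4$ they touch themselves, each other and the boundary. These phases correspond to the dilute and the dense loop model.

Since the work of Nienhuis \cite{Nie}, the two phases have been treated in physics as branches of one analytic family, and formulas derived in one phase are continued to the other. For more than a few marked points, this has lacked a justification. The laws of $\SLE_\kappa$ for different $\kappa$ are mutually singular, and some natural probabilities do fail to be analytic at $\kappa=4$. For example, the probability that a loop touches the boundary vanishes for $\kappa\le4$ and not for $\kappa>4$. We show that no such singularity is seen by finitely many interior points.

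\begin{theorem}[See Theorems~\ref{thm:main} and~\ref{thm:plane} for fuller statements]
Fix finitely many points in a simply connected domain. Every event which depends only on the numbers of $\CLE_\kappa$ loops surrounding the various subsets of these points has a probability which is real-analytic in $\kappa\in(8/3,8)$.
\end{theorem}

\subsubsection*{Motivation from the conformal bootstrap}
Recent probabilistic work on the CLE bootstrap is carried out for $\kappa\in(8/3,4)$ \cite{JSW,Boot}. Jin, Sun and Wu \cite{JSW} extend their formulas to $\kappa\in(4,8)$ formally, on the grounds that the known structure constants have one analytic expression in both phases. By our theorem, any identity for the observables below which holds on an interval of $\kappa$, and whose other side is analytic, holds for every $\kappa$.

\subsubsection*{Relationship to other work}
As far as we know, analyticity in $\kappa$ was previously available only for quantities that have been computed. Examples are the law of the conformal radius \cite{SSW}, the hook-up probability \cite{MW18} and the three-point functions on the sphere \cite{ACSW}; see \cite{MW26} for a recent account of such formulas. Continuity of the loop around a point is known as $\kappa\uparrow4$ \cite{ACSW} and as $\kappa\downarrow4$ \cite{AHPS}. Lawler, Schramm and Werner \cite{LSW} proved that the Brownian intersection exponents are analytic. There the parameter enters through a weight on a fixed process, whereas here it changes the process.

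\subsection{Setup}

Let $U\subsetneq\C$ be simply connected and let $z_1,\dots,z_n\in U$ be distinct. Consider a nested $\CLE_\kappa$ in $U$. A loop \emph{surrounds} a point if it has non-zero winding number around it. For $S\subseteq[n]=\{1,\dots,n\}$ with $|S|\ge2$, let $N_S$ be the number of loops which surround $z_j$ exactly for $j\in S$, and write $N=(N_S)_S$.

Consider the outermost loop which surrounds $z_j$ and no other marked point. Let $R_j$ be the conformal radius, seen from $z_j$, of the component of its complement which contains $z_j$. For a bounded function $F$ and $\xi\in\R^n$, put
\begin{equation}\label{eq:Phi}
\Phi(\kappa)=\E_\kappa\Big[F(N)\prod_{j=1}^nR_j^{\,i\xi_j}\Big].
\end{equation}
These expectations determine the joint law of $N$ and $(R_j)$. They include the correlation functions of \cite{JSW} with purely imaginary conformal weights and loop fugacity of modulus at most one.

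\subsection{Main results}

\begin{theorem}\label{thm:main}
The function $\Phi$ is real-analytic on $(8/3,8)$.
\end{theorem}

\begin{theorem}\label{thm:plane}
The same holds for the whole-plane nested $\CLE_\kappa$, provided that $n\ge2$ and $F$ does not depend on $N_{[n]}$.
\end{theorem}

For $\kappa\le4$, the outermost loops are the outer boundaries of the outermost clusters of a Brownian loop soup of intensity $\mathsf c=(3\kappa-8)(6-\kappa)/(2\kappa)$ \cite{SW}. Put $s(\kappa)=\sqrt{3/(2\kappa)}\,(\kappa-4)$. This is an analytic diffeomorphism of $(8/3,8)$ onto $(-1,\sqrt3)$, with $\mathsf c=1-s^2$ and $s(16/\kappa)=-s(\kappa)$. Taking $F=\mathbf 1_{N_{[n]}\ge1}$ gives the following.

\begin{corollary}
For $n\ge2$ there is a real-analytic function $p$ on $(-1,\sqrt3)$ such that, for $\mathsf c\in(0,1]$, one cluster of the loop soup of intensity $\mathsf c$ surrounds all of $z_1,\dots,z_n$ with probability $p(-\sqrt{1-\mathsf c})$. The value $p(\sqrt{1-\mathsf c})$ is the probability that one $\CLE_{16/\kappa}$ loop surrounds all these points, and $p(1)$ is this probability for $\CLE_6$.
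\end{corollary}

\begin{remark}
We do not prove any particular bootstrap formula. We also do not treat negative real powers of the $R_j$, or the renormalized cluster connectivities which arise as their limits.
\end{remark}

\subsection{Techniques and strategy of proof}

We use an idea going back to Bernstein. A function is analytic if it can be approximated on an interval, with error $e^{-cm}$, by functions which are holomorphic and bounded by $e^{Cm}$ in a fixed complex neighborhood. Our approximations come from running $m$ steps of a Markovian exploration. After these steps the marked points split into two distant groups, which are nearly independent, and we use induction on $n$.

The main task is to show that one step is a bounded operator depending holomorphically on $\kappa$. While a single loop is being traced, this is an energy estimate. The difficulty is the start of new loops. The usual exploration is driven by a Bessel process whose dimension depends on $\kappa$, and its drift has to be defined differently on the two sides of $\kappa=4$.

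We therefore root each new loop at an independent random boundary point, following the uniform exploration of Werner and Wu \cite{WW}. This gives a single construction for all $\kappa$. It also has an analytic benefit. Between loops, the marked points evolve by a jump process whose generator is \emph{elliptic}, of order $\alpha/2$ with $\alpha=8/\kappa-1$. An elliptic operator stays invertible under a small complex change of its order. We represent the generator as a Dirichlet-to-Neumann map, in the spirit of \cite{MO,CS}. Polynomial interpolation provides coordinates in which the ellipticity is uniform even as marked points collide or approach the boundary.

\subsection{Outline}

\noindent\emph{Section~\ref{sec:prelim}: Preliminaries.} We add a partly traced loop to the setup and construct the exploration.

\noindent\emph{Section~\ref{sec:real}: Distant points decorrelate.} We prove the estimates for real $\kappa$.

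\noindent\emph{Section~\ref{sec:step}: One step is analytic.} We continue the transition operator to complex $\kappa$.

\noindent\emph{Section~\ref{sec:end}: Completion of the proofs.} We iterate the step.

\section{Preliminaries}\label{sec:prelim}

We fix $n$, $\xi$, a point $\kappa_0\in(8/3,8)$ and a small compact interval around it. Real values of $\kappa$ lie in this interval. The constants $c,C>0$ depend only on these choices and may change from line to line. We write $\alpha=8/\kappa-1\in(0,2)$ and $\alpha_0=8/\kappa_0-1$.

\subsection{States}

A \emph{state} $x$ consists of $U$, the marked points, and a boundary arc $J$ with endpoints $W$ and $O$. A \emph{configuration} in state $x$ consists of a chordal $\SLE_\kappa$ curve $\eta$ from $W$ to $O$, called the \emph{chord}, and conditionally independent nested CLEs in the components of $U\setminus\eta$. The arc may be trivial, and then $\eta=\emptyset$. In that case we allow $U$ to be a disjoint union of simply connected domains.

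Let $I$ be the set of $j$ for which $z_j$ is on the same side of $\eta$ as $J$, with $I=\emptyset$ if $J$ is trivial. We define $N$ and $R_j$ using the loops and not the chord. Let $A_j^0$ be the component of $U\setminus\eta$ containing $z_j$. For $k\geq 1$, let $A_j^k$ be the component containing $z_j$ of the complement of the $k$th loop around $z_j$.

Define a complex measure on the countable set of values of $(I,N)$ by
\[
u_\kappa(x,F)=\int F\,d\mu_\kappa(x)=\E\Big[F(I,N)\prod_j\big(R_j/\CR(z_j;U)\big)^{i\xi_j}\Big].
\]
It is invariant under conformal and anticonformal maps, and its $\ell^1$ norm satisfies $\|\mu_\kappa(x)\|\le1$. For $S\subset[n]$, let $x_S$ be the state with only the points indexed by $S$. We regard $\mu(x_S)\otimes\mu(x_{S^c})$ as a measure on values of $(I,N)$ by taking the union of the sets $I$, and setting $N_T=0$ when $T$ meets both $S$ and $S^c$.

If $z_i$ and $z_j$ are at hyperbolic distance $d$, put $h_{ij}=\sinh^{-2}(d/2)$. Put $h_{ij}=0$ if they are in different components. This quantity decreases when $U$ shrinks, and in $\Hp$ it equals $4\im z_i\im z_j/|z_i-z_j|^2$. Let
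\[
H(x)=2+\max_{i\ne j}h_{ij},\qquad D(x)=\max_{i\ne j}|\log h_{ij}|,
\]
with empty maxima equal to $0$. Along a chordal Loewner chain $g_t$ driven by $W_t$, with $X_j=g_t(z_j)-W_t$,
\begin{equation}\label{eq:loewner}
\partial_t\log h_{ij}=-\frac{2|X_i-\overline{X_j}|^2}{|X_i|^2|X_j|^2},\qquad
\partial_t\log\CR(z_j)=-\frac{4(\im X_j)^2}{|X_j|^4}.
\end{equation}

\subsection{One-point estimates}

By \cite{SSW}, the decrements of $\log\CR(z_j;A_j^k)$, $k\ge0$, are independent copies of a variable $Y>0$. Its density is positive and jointly continuous in $\kappa$ and the argument, and
\begin{equation}\label{eq:ssw}
\E e^{rY}=\frac{-\cos(4\pi/\kappa)}{\cos\big(\pi\sqrt{(1-4/\kappa)^2+8r/\kappa}\big)},\qquad \re r<1-\frac2\kappa-\frac{3\kappa}{32}.
\end{equation}
In particular, $Y$ has uniformly exponential tails. Also $w_j(\kappa)=\E e^{-i\xi_jY}$ is holomorphic and non-zero near $\kappa_0$.

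\begin{lemma}\label{lem:sle}
Let $\eta$ be an $\SLE_\kappa$ in $\Hp$ from $0$ to $\infty$ and let $z\in\Hp$. Put $\theta_t=\arg(g_t(z)-W_t)$ and $\Delta=\log\CR(z;\Hp)-\log\CR(z;\Hp\setminus\eta)$.
\begin{enumerate}
\item If $\sin\theta_0\le\varepsilon$, then outside an event of probability $C\varepsilon^c$ we have $\Delta\le C\varepsilon$, and $z$ is on the side of the half-line to which it is closer in angle.
\item We have $\Pb[\Delta>r]\le Ce^{-cr}$.
\item If $|z|\le1\le t$, then outside an event of probability $Ct^{-c}$, either $z$ is swallowed by time $t$ or $\sin\theta_t\le t^{-c}$.
\item For either side and real $\xi_1$, the function $\E[e^{-i\xi_1\Delta};\ z\text{ is on that side}]$ extends holomorphically to a disk around $\kappa_0$. The disk and a bound on the extension can be chosen independently of $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X=g_t(z)-W_t$ and use the clock $s=\int|X|^{-2}dt$. Then
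\[
d\theta=(\kappa-4)\sin\theta\cos\theta\,ds+\sqrt\kappa\sin\theta\,dB_s,\qquad \Delta=4\int_0^\infty\sin^2\theta\,ds .
\]
For $b=\min(\alpha/2,1)$, the drift of $\sin^b\theta$ is $-\frac{\kappa b}2\big((\alpha-b)\cos^2\theta+\sin^2\theta\big)\sin^b\theta$. Thus $M=\sup_se^{cs}\sin\theta_s$ satisfies $\Pb[M\ge r]\le(\sin\theta_0/r)^b$. The limit of $\theta$ determines the side, and $\Delta\le C\min(M^2,1+\log_+M)$. This gives (1) and (2).

The process $\log|X|$ has bounded coefficients in the clock $s$. So $s=m$ is reached by capacity time $e^{Cm}$ outside an event of probability $e^{-m}$. This gives (3).

For (4), consider $\frac\kappa2\psi''+(\kappa-4)\cot\theta\,\psi'=4i\xi_1\psi$. In the variable $\sin^2(\theta/2)$ this is hypergeometric, with exponents $0$ and $\alpha/2$ at both endpoints. The solution with $\psi\sim\theta^\alpha$ at $0$ is therefore holomorphic in $\kappa$, and is continuous and uniformly bounded on $[0,\pi]$. For real $\kappa$, optional stopping gives $\psi(\theta_0)=\psi(\pi)\E[e^{-i\xi_1\Delta};\theta_\infty=\pi]$. In particular $\psi(\pi)\ne0$, and (4) follows.
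\end{proof}

For $\xi_1=0$ this is Schramm's formula \cite{Sch}. It shows that each side has probability bounded below when $\sin\theta_0$ is bounded below.

\subsection{The exploration}\label{sec:explo}

We recall the standard facts about CLE; see \cite{She,SW,WW,MSW}, and \cite{IG3,IG4} for the input needed when $\kappa>4$. The nested ensemble is locally finite, and its law is invariant under conformal and anticonformal maps. In $\Hp$ it can be explored from any boundary point toward $\infty$ by $\SLE_\kappa(\kappa-6)$, with driving function $W$ and force point $O$.

Here $Z=W-O$, and $|Z|/\sqrt\kappa$ is a reflected Bessel process of dimension $2-\alpha$. The process $O$ is continuous and satisfies $dO=-2\,dt/Z$, in the principal value sense if $\kappa\le4$. For $\kappa\le4$ the excursions of $Z$ have independent fair signs. For $\kappa>4$ they all have the same sign, and either sign may be chosen.

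At a stopping time $t$, the map $g_t$ sends what remains in the unbounded component to a configuration in the state whose arc lies between $O_t$ and $W_t$. The chord is the unfinished part of the current loop, and that loop surrounds the points on the side of the arc. The loops met earlier surround no point of the unbounded component. Similarly, an initial chord seen from $\infty$ is an $\SLE_\kappa(\kappa-6)$ until $Z$ hits $0$ \cite{SchW}.

We modify this process as follows. Fix a smooth probability density $\rho$ supported in $[-\frac12,\frac12]$. Start from $(W_0,O_0)$ and run the equations above until the first time $\zeta$ that $Z=0$. Give each later excursion of $Z$ an independent fair sign and an independent \emph{root} $\theta$ with density $\rho$. During the excursion, $O$ starts from $\theta$ and solves $dO=-2\,dt/Z$. Then $W=O+Z$ is defined for almost every time, and it drives a Loewner chain.

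Let $\nn$ be the resulting excursion measure; see \cite[Chapters XI and XII]{RY} for the excursion theory we use. We normalize it so that its occupation measure for $Z$ is $|Z|^{1-\alpha}dZ$. The duration $\tau$ has density $C\tau^{-1-\alpha/2}$. Given $\tau$, the process $|Z|/\sqrt\kappa$ is a Bessel bridge of dimension $2+\alpha$. Consequently
\begin{equation}\label{eq:osc}
\nn\big[\sup|W-\theta|^2\,\big|\,\tau\big]\le C\tau .
\end{equation}
Uniformly in the starting point, we also have
\begin{equation}\label{eq:invZ}
\E\int_0^{t\wedge\zeta}\frac{ds}{|Z_s|}\le C\sqrt t .
\end{equation}
This follows by applying It\^o's formula to $(|Z|\wedge\sqrt t)^b$ with $b=\min(\alpha,1)/2$.

A state in $\Hp$ is \emph{admissible} if all $z_j\in B(-10,1)$, $|W|\le\frac12$, $O\in[-11,1]$, and $J$ is the bounded arc between $O$ and $W$. Put $\chi=1-W^2$. A small $T_0>0$ and a large $\lambda$ will be fixed in Section~\ref{sec:step}. Take $t_0$ uniform on $[0,T_0]$ and $T$ uniform on $[2T_0,3T_0]$, independently. Let $\sigma$ be the minimum of $T-t_0$ and the ringing time of a clock of rate $\lambda\chi^{-2}$.

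The clock a.s.\ rings before $|W|$ reaches $1$. Indeed, at that hitting time $Z\neq0$ a.s., so $W$ is locally a Brownian motion with bounded drift, and $\int\chi^{-2}dt$ diverges. Up to time $\sigma$ we have $O\in[-12,3]$, and $g_t$ is $C^1$-close to the identity on $B(-10,1)$. A \emph{step} takes an admissible $x$ to the state $x_\sigma$.

\begin{lemma}\label{lem:progress}
From any admissible state, $\Pb[\sigma\ge c]\ge c$. If $J$ is trivial, then $\Pb[\sigma\ge c,\ |Z_\sigma|\ge c]\ge c$.
\end{lemma}

\begin{proof}
By \eqref{eq:osc}, $\nn[\sup|W-\theta|>\frac14]\le C$. The local time of $Z$ at time $t$ has mean at most $Ct^{\alpha/2}$. Together with \eqref{eq:invZ}, this shows that $|W|\le\frac34$ on $[0,2t]$ with probability tending to one as $t\to0$, uniformly. On this event the rate of the clock is bounded above and below. For the second claim, note that by scaling, with high probability $|Z|\geq c\sqrt t$ on most of $[t,2t]$.
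\end{proof}

The \emph{record} of a configuration consists of $I$ and, for every $j$ and $k\ge1$, the radius $\CR(z_j;A_j^k)$ and the set of marked points surrounded by the $k$th loop around $z_j$.

\begin{proposition}\label{prop:markov}
Take a step from $x$, sample a configuration in state $x_\sigma$, and pull it back by $g_\sigma$. If $\sigma>\zeta$, count its chord as a loop and set $I=\emptyset$. The result has the same record, in law, as a configuration in state $x$.
\end{proposition}

\begin{proof}
We use the approximation of \cite{WW}. After time $\zeta$, run the standard exploration in blocks of local time $\varepsilon$. Start each block at a fresh root with density $\rho$. If $\kappa>4$, also choose a fresh fair sign for each block. For this process, with the same stopping rule, the assertion follows from the facts recalled above.

Use the same $|Z|$ for all $\varepsilon$, and fix $\delta>0$. As $\varepsilon\to0$, the finitely many excursions longer than $\delta$ that start before time $3T_0$ lie in distinct blocks with probability tending to one. We may therefore give these blocks the roots and signs of the modified process. In such a block, the displacement of $O$ outside the long excursion tends to zero in probability. In every other block the displacement is uniformly small when $\delta$ is small, by the continuity of $O$ in the standard exploration.

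Letting $\varepsilon\to0$ and then $\delta\to0$, we see that $(W,O)$ converges on each excursion interval. The short excursions have negligible total duration. During them $W$ stays close to $[-\frac12,\frac12]$, or to the end value of a long excursion. Hence $\sigma$, $x_\sigma$ and $g_\sigma$ converge in probability.

Finally, $Z_\sigma\ne0$ a.s., and at such states the law of the record and of the radii $\CR(z_j;A_j^0)$ is continuous. Indeed, moving $W$ and $O$ amounts to an affine motion of the marked points, and a.s.\ each $z_j$ lies in the open set $A_j^k$ for every $k$.
\end{proof}

Let $\Delta_j$ be the decrease of $\log\CR(z_j)$ during the step. For $n\ge2$, Proposition~\ref{prop:markov} gives
\begin{equation}\label{eq:markov}
u(x,F)=\E\big[e^{-i\xi\cdot\Delta}u(x_\sigma,F_\sigma)\big].
\end{equation}
Here $F_\sigma=F$ if $\sigma<\zeta$. Otherwise $F_\sigma=F'$, where
\begin{equation}\label{eq:Fprime}
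F'(I,N)=\begin{cases}F(\emptyset,N+e_I)&|I|\ge2,\\ w_j(\kappa)^{-1}F(\emptyset,N)&I=\{j\},\\ F(\emptyset,N)&I=\emptyset,\end{cases}
\end{equation}
and $e_I$ adds one to $N_I$. The factor $w_j^{-1}$ appears because, when $I=\{j\}$, the chord itself completes the loop that defines $R_j$.

\section{Distant points decorrelate}\label{sec:real}

This section proves the following two estimates for real $\kappa$. Put
\[
\ell_j=\min\big(\dist(z_j,\partial U),\ \min_{i\ne j}|z_i-z_j|\big).
\]

\begin{proposition}\label{prop:holder}
If $x'$ is obtained from $x$ by moving each $z_j$ by at most $\delta\ell_j$, then $\|\mu(x)-\mu(x')\|\le C\delta^c$.
\end{proposition}

\begin{proposition}\label{prop:split}
Suppose that $J$ is non-trivial and that the marked points have hyperbolic diameter at least $m$. There is a proper non-empty $S\subset[n]$, chosen measurably and independently of $\kappa$, such that
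\[
\|\mu(x)-\mu(x_S)\otimes\mu(x_{S^c})\|\le H(x)^Ce^{-cm}.
\]
\end{proposition}

\subsection{Isolating a point}

Suppose that $J$ is trivial. A \emph{round at $z_i$} is defined as follows. Map the component of $z_i$ to $\Hp$ so that its marked points lie in $B(-10,1)$ and $\im z_i\ge c$. This is possible because, seen from $z_i$, some boundary point has a neighborhood of definite size which is free of marked points. Take a step from $W=O=0$, and then sample the whole chord. The new state again has trivial arc.

By Proposition~\ref{prop:markov}, we may sample records by performing successive rounds. Each round reveals at most one loop which surrounds marked points.

\begin{lemma}\label{lem:round}
Suppose that $J$ is trivial.
\begin{enumerate}
\item If $h_{ij}\le\varepsilon$, then outside an event of probability $C\varepsilon^c$, a round at $z_i$ reveals no loop surrounding $z_j$ and decreases $\log\CR(z_j)$ by at most $C\varepsilon$.
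\item For $k\ge1$, outside an event of probability $e^{-k}$, the point $z_i$ is the only marked point in its component after $C(\log H+k)$ rounds at $z_i$. In particular, at most this many loops surround both $z_i$ and another marked point.
\end{enumerate}
\end{lemma}

\begin{proof}
If $h_{ij}\le\varepsilon$ and the points share a component, then $\im z_j\le C\varepsilon$ in the chart. By \eqref{eq:loewner}, the step decreases $\log\CR(z_j)$ by at most $C\varepsilon^2$. The resulting arc has harmonic measure at most $C\varepsilon$ from $z_j$. Now (1) follows from Lemma~\ref{lem:sle}(1).

By \eqref{eq:loewner} and Lemma~\ref{lem:progress}, each round has conditional probability at least $c$ of multiplying every $h_{ij}$, $j\ne i$, by at most $1-c$. So for a fixed small $\varepsilon$, all these $h_{ij}$ are below $\varepsilon$ after $C(\log H+k)$ rounds, outside probability $e^{-k}/2$. In each later round the revealed loop surrounds $z_i$ with probability at least $c$, by Lemma~\ref{lem:progress} and Schramm's formula. By (1), it surrounds another marked point with probability at most $C\varepsilon^c$. So each later round isolates $z_i$ with probability bounded below.
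\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:holder}]
Use the same configuration for both sets of points. Let $k_j$ be the first $k\ge0$ with $\CR(z_j;A_j^k)\le\ell_j$, and let $K=\lfloor c\log(1/\delta)\rfloor$ with $c$ small. By \eqref{eq:ssw} and Lemma~\ref{lem:sle}(2), the overshoot of $-\log\CR$ at $k_j$ has a uniformly exponential tail. So outside probability $C\delta^c$,
\[
\CR(z_j;A_j^{k_j+K+1})\ge\sqrt\delta\,\ell_j\quad\text{for all }j.
\]
By the Koebe estimates, $z_j'$ then lies in $A_j^k$ for all $k\le k_j+K+1$. The conformal radii of these sets from $z_j$ and from $z_j'$ have ratio $1+O(\sqrt\delta)$.

The Koebe estimates also give $h_{ij}\le C$ in $A_j^{k_j}$ for all $i\ne j$, for both sets of points. Apply Lemma~\ref{lem:round}(2) in this domain; only the quantities $h_{ij}$ involving the chosen point enter its proof. Outside probability $C\delta^c$, at most $K$ further loops surround $z_j$ and another unprimed point, and likewise for the primed points. On these events $(I,N)$ is the same for both sets, and the phases differ by $O(\sqrt\delta)$.
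\end{proof}

\subsection{Decorrelation without a chord}

\begin{lemma}\label{lem:cle}
Suppose that $J$ is trivial.
\begin{enumerate}
\item If $h_{ij}\le\varepsilon$ for all $i\in S$ and $j\notin S$, then $\|\mu(x)-\mu(x_S)\otimes\mu(x_{S^c})\|\le H^C\varepsilon^c$.
\item Let $x'$ be obtained by replacing $U$ with $U'\subseteq U$. If each $\log\CR(z_j)$ decreases by at most $\delta$, then $\|\mu(x)-\mu(x')\|\le H^C\delta^c$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $n$. For $n=1$ there is nothing to prove, since $\mu$ does not depend on $U$.

\step{1}{Proof of (1)} Perform rounds at the points of $S$ until each of them is isolated. The $h_{ij}$ only decrease. By Lemma~\ref{lem:round}, the following hold outside probability $H^C\varepsilon^c$:
\begin{itemize}
\item at most $C\log(H/\varepsilon)$ rounds are used;
\item no revealed loop surrounds a point of $S^c$;
\item $\log\CR(z_j)$ decreases by at most $H^C\varepsilon^c$ for every $j\in S^c$.
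\end{itemize}
On this event the full data $(N,(R_j))$ is the union of the data of $S$ and of $S^c$. These two are conditionally independent given the rounds. By (2) for fewer points, the conditional measure for $S^c$, including its phase, is within $H^C\varepsilon^c$ of $\mu(x_{S^c})$. Taking expectations gives (1).

\step{2}{Proof of (2)} Join $i$ and $j$ when $h_{ij}\ge\delta^{1/(4n)}$. If this graph is disconnected, apply (1) to both $x$ and $x'$ and use the induction hypothesis.

Otherwise all the points are in one component. Map it to the unit disk with $z_1=0$. Then $1-|z_j|\ge c\delta^{1/4}$ and $\ell_j\ge c\delta^{1/4}/\sqrt H$. Let $f$ map the disk conformally onto the component of $U'$ containing $0$, with $f(0)=0$ and $f'(0)\ge e^{-\delta}$. The function $1-f(z)/z$ has non-negative real part, so $|f(z)-z|\le C\delta/(1-|z|)$. By Rouch\'e's theorem, $z_j=f(z_j')$ with $|z_j'-z_j|\le C\delta^{3/4}$. Now apply Proposition~\ref{prop:holder}.
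\end{proof}

\subsection{Decorrelation with a chord}

\begin{proof}[Proof of Proposition~\ref{prop:split}]
We may assume that $m$ is large, and that the chord runs from $0$ to $\infty$ in $\Hp$. Put $a=1/(12n)$.

\step{1}{Choice of $S$ and of a time $t$} Suppose first that some point has $\sin\arg z_j\le e^{-am}$. Join points at hyperbolic distance at most $am/(2n)$, and let $S$ be the cluster of $j$. Then $S\ne[n]$. Since $\log\sin\arg z$ is $1$-Lipschitz, all points of $S$ satisfy $\sin\arg z\le e^{-am/2}$. Take $t=0$.

Otherwise every point is within distance $am+C$ of the imaginary axis. So the largest modulus exceeds the smallest by a factor of at least $e^{m/2}$. After scaling, there is an $S$ whose points have modulus at most $\varepsilon=e^{-m/(2n)}$, while the other points have modulus at least $1$. Take $t=\varepsilon$. Outside probability $C\varepsilon$, the map $g_t-W_t$ moves each point of $S^c$ by at most $C\varepsilon^{1/3}$. For these points $\ell_j\ge ce^{-am}/\sqrt H$, and $\log\CR(z_j)$ decreases by at most $C\varepsilon$.

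In both cases $h_{ij}\le Ce^{-cm}$ between $S$ and $S^c$. Moreover, outside probability $Ce^{-cm}$, each point of $S$ is swallowed by time $t$ or has $\sin\theta_t\le e^{-cm}$. In the second case this follows from Lemma~\ref{lem:sle}(3) and scaling.

\step{2}{Factorization} Condition on the whole chord. By Lemma~\ref{lem:cle}(1), the conditional measure is within $H^Ce^{-cm}$ of the product of its parts for $S$ and $S^c$. By Lemmas~\ref{lem:sle}(1) and~\ref{lem:cle}(2), the part for $S$ is, up to an error of mean $H^Ce^{-cm}$, a function of $\eta[0,t]$. By Proposition~\ref{prop:holder}, the conditional expectation of the part for $S^c$ given $\eta[0,t]$ is $\mu(x_{S^c})$, up to an error of the same size. Taking expectations completes the proof.
\end{proof}

\section{One step is analytic}\label{sec:step}

Let $K(z)=\{z_j,\overline{z_j}:j\in[n]\}$. Let $\cX$ be the set of admissible $(z,W,O)$ with $\diam K(z)>\frac1{10}$. Let $\cX'$ be the set where
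\[
K(z)\subset\overline{B(-10,\tfrac32)},\qquad \diam K(z)\ge\tfrac1{20},\qquad |W|\le1,\qquad O\in[-12,3].
\]
A step maps $\cX$ into $\cX'$. We give both sets the finite measure $|Z|^{1-\alpha_0}\,dz\,dW\,dO$. The goal of this section is the following.

\begin{proposition}\label{prop:step}
For suitable $T_0$ and $\lambda$, the operator
\[
(f_0,f_1)\longmapsto\E_x\big[e^{-i\xi\cdot\Delta}\big(f_0(x_\sigma)\mathbf 1_{\sigma<\zeta}+f_1(x_\sigma)\mathbf 1_{\sigma>\zeta}\big)\big]
\]
extends, on a disk around $\kappa_0$, to a bounded holomorphic family of operators $L^2(\cX')^2\to L^2(\cX)$.
\end{proposition}

\subsection{Coordinates that do not degenerate}

Fix base points $a_1,\dots,a_n$ in the closure of $B(-10,2)\cap\Hp$, and put $\Pi(z)=\prod_j(z-a_j)^2(z-\overline{a_j})^2$. Identify the algebra $\mathbb A=\R[z]/(\Pi)$ with the polynomials $q$ of degree less than $4n$, and so with $\R^{4n}$. For small $q$ and $|W|\le1$, the element $z+q-W$ is invertible in $\mathbb A$. Consider
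\begin{equation}\label{eq:q}
\dot t=1,\qquad \dot q=2\,(z+q-W)^{-1}.
\end{equation}
Under this equation, $z_j=a_j+q(a_j)$ solves the Loewner equation and $1+q'(a_j)$ solves its linearization. So $e^{-\Delta_j}$ is the ratio of the final and initial values of $r_j(q)=\im z_j/|1+q'(a_j)|$.

Write $y=(t,q)\in\R^\nu$, with $\nu=4n+1$, and write \eqref{eq:q} as $\dot y=b(W,y)$. The field $b$ is smooth in all its arguments, including the base points.

\begin{lemma}\label{lem:span}
There is $r_0>0$ such that, for $|q|\le3r_0$ and any distinct $\theta_1,\dots,\theta_\nu\in[-1,1]$, the vectors $b(\theta_i,y)$ form a basis of $\R^\nu$.
\end{lemma}

\begin{proof}
Put $g=z+q$. The powers $1,g,\dots,g^{4n-1}$ span $\mathbb A$ when $q=0$. By compactness they do so for all small $q$, uniformly in the base points. Suppose that $c_0+L((g-\theta)^{-1})$ vanishes at every $\theta_i$, where $L$ is a linear functional. Multiplying by the characteristic polynomial of $g$ gives a polynomial of degree at most $4n$ with $4n+1$ zeros. So the expression vanishes identically. Expanding at $\theta=\infty$ gives $c_0=0$ and $L(g^k)=0$ for all $k\geq0$. Hence $L=0$.
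\end{proof}

Decrease $r_0$ so that $z+q(z)$ is $C^1$-close to the identity on $B(-10,3)$ for $|q|\le3r_0$. Extend $b$ to all $y$ by precomposing with a smooth map $\R^{4n}\to B(0,3r_0)$ which has bounded derivatives and is the identity on $B(0,2r_0)$. Choose $T_0$ small, with $3T_0\sup|b|\le r_0$. A step started from $|q|\le r_0$ then does not see the modification. By compactness, all the estimates below are uniform in the base points.

We now consider the process $X=(Z,O,y)$ on $\Omega=\{Z\ne0,\ |W|<1\}\times\R^\nu$, with the survival weight $k_s=\exp(-\lambda\int_0^s\chi^{-2})$. During an excursion its generator is
\[
\cL=\cL_0-\lambda\chi^{-2},\qquad
\cL_0=\frac\kappa2\Big(\partial_Z^2+\frac{1-\alpha}Z\partial_Z\Big)-\frac2Z\partial_O+b\cdot\nabla_y .
\]
Here $\partial_Z$ is taken at fixed $O$. Let $\hat\cL$ be the formal transpose of $\cL$ with respect to $|Z|^{1-\alpha}\,dZ\,dO\,dy$. It is obtained by changing the signs of the two transport terms and adding $-\operatorname{div}b$. For real $\kappa$, define
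\[
\sR g=\E\int_0^\zeta k_sg(X_s)\,ds,\qquad \sP\phi=\E[k_\zeta\phi(y_\zeta)],\qquad \sM g(y)=\nn_y\int_0^\tau k_sg(X_s)\,ds .
\]
Define $\hat\sR$ in the same way as $\sR$, using $\hat\cL$.

\subsection{The process killed at zero}

Let $\|\cdot\|_\gamma$ be the norm of $L^2(\Omega,|Z|^\gamma dZ\,dO\,dy)$, and put $\omega=(Z^{-2}+\chi^{-2})^{1/2}$.

\begin{lemma}\label{lem:R}
If $\lambda$ is large, then $\sR$ and $\hat\sR$ extend holomorphically to a disk around $\kappa_0$. For $|p|\le2$ and real $\gamma$ close to $1-\alpha_0$, they satisfy
\[
\|\omega\chi^p\sR g\|_\gamma+\|\omega\chi^p\hat\sR g\|_\gamma\le C\|\omega^{-1}\chi^pg\|_\gamma .
\]
\end{lemma}

\begin{proof}
Let $v\in C_c^\infty(\Omega)$. Take first $\kappa=\kappa_0$, $\gamma=1-\alpha_0$ and $p=0$. Integration by parts gives
\[
\re\langle-\cL v,v\rangle_\gamma\ge\tfrac{\kappa_0}2\|\partial_Zv\|_\gamma^2+(\lambda-C)\|v/\chi\|_\gamma^2 .
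\]
Hardy's inequality gives $\|\partial_Zv\|_\gamma\ge\frac{\alpha_0}2\|v/Z\|_\gamma$.

A small complex change of $\kappa$, or a small real change of $\gamma$, adds a small multiple of $\|\partial_Zv\|^2+\|v/Z\|^2$. Inserting the weight $\chi^{2p}$ adds terms bounded by
\[
C\|\chi^{p-1}v\|\big(\|\chi^p\partial_Zv\|+\|\chi^pv/Z\|+\|\chi^{p-1}v\|\big).
\]
For large $\lambda$ we conclude that $\re\langle-\cL v,\chi^{2p}v\rangle_\gamma\ge c\|\omega\chi^pv\|_\gamma^2$. The same holds for $\hat\cL$.

Exhaust $\Omega$ by smooth relatively compact subsets. On each of them add $\varepsilon$ times the Laplacian in all variables, with $\varepsilon$ small enough to preserve the estimate. The Lax--Milgram theorem gives Dirichlet inverses which are holomorphic in $\kappa$ and satisfy the asserted bound. For real $\kappa$ they are given by the Feynman--Kac formula. So for $g\in C_c^\infty(\Omega)$ they converge to $\sR g$, if $\varepsilon\to0$ fast enough along the exhaustion. Vitali's theorem gives convergence for complex $\kappa$, and density extends the result to general $g$.
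\end{proof}

We fix $\lambda$ so large that Lemma~\ref{lem:R} holds, and so that $\lambda$ dominates the exponential growth rates of the flow of $b$ acting on $L^2(\R^\nu)$ and $H^1(\R^\nu)$.

\subsection{The process between excursions}

For an excursion, let $G:\R^\nu\to\R^\nu$ be the flow map of $y$, and let $k$ be the total survival weight. Between excursions, $y$ is a killed jump process with generator
\[
\sA\phi=\nn[k\,\phi\circ G-\phi].
\]
By \eqref{eq:osc}, $0<\nn[1-k]<\infty$. Since $\alpha<2$, the operator $\sA:H^1\to L^2$ is bounded.

Let $\sV$ be the potential operator of the jump process. By the choice of $\lambda$, its semigroup decays exponentially on $L^2$ and on $H^1$. Hence $\sV$ is bounded on both spaces, and
\begin{equation}\label{eq:AV}
-\sA\sV=\mathrm{Id}\quad\text{on }H^1 .
\end{equation}
Put $\Lambda=(1-\Delta_y)^{1/2}$, where $\Delta_y$ is the Laplacian in $y$, and write $|\phi|_s=\|\Lambda^s\phi\|_{L^2}$.

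\begin{lemma}\label{lem:bounds}
On a disk around $\kappa_0$, the following extend to bounded holomorphic families:
\begin{enumerate}
\item $\sB_\kappa=\Lambda^{-\alpha/4}\sA\Lambda^{-\alpha/4}$, acting on $L^2(\R^\nu)$;
\item $\sP\Lambda^{-\alpha/4}$, from $L^2(\R^\nu)$ to the space with norm $\|\cdot\|_{1-\alpha_0}$ on $\{|W|\le\frac12,\ |Z|\le13\}$;
\item $f\mapsto\Lambda^{-\alpha/4}\sM(\chi^{-2}f)$, from the space with norm $\|\cdot\|_{1-\alpha_0}$ on $\{|Z|\le13\}$ to $L^2(\R^\nu)$.
\end{enumerate}
\end{lemma}

\begin{proof}
\step{1}{Formulas for real $\kappa$} Let $\phi$ and $\psi$ be Schwartz functions. Put $\sE\phi=e^{-Z^2\Lambda}\phi$ and $\Psi=\rho(W)\sE\psi$. We have
\[
\cL_0\sE\phi=\kappa\big(2Z^2\Lambda^2-(2-\alpha)\Lambda\big)\sE\phi+b\cdot\nabla_y\sE\phi,
\]
which is bounded. Dynkin's formula gives
\begin{equation}\label{eq:P}
\sP\phi=\sE\phi+\sR\cL\sE\phi,\qquad \sA\phi=\sM\cL\sE\phi .
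\end{equation}
For the second identity, start the excursion when $|Z|$ first reaches $\delta$. The part omitted contributes $O(\delta^{2-\alpha})$, which tends to $0$.

Next we reverse time. Under the excursion measure, with a time $s$ sampled from Lebesgue measure, $Z_s$ has density $|Z|^{1-\alpha}$. Given $Z_s$, the reversed past of $Z$ is the same diffusion run until it hits $0$. Given the path of $Z$, the map $(\theta,y_0)\mapsto(O_s,y_s)$ has Jacobian $\exp\int_0^s\operatorname{div}b$. Therefore
\begin{equation}\label{eq:M}
\int\psi\,\sM g\,dy=\int_\Omega|Z|^{1-\alpha}g\,\hat\sP\psi,\qquad \hat\sP\psi=\Psi+\hat\sR\hat\cL\Psi .
\end{equation}
Here $\hat\sP\psi$ is the expectation of $\rho(O_\zeta)\psi(y_\zeta)$ for the weighted process generated by $\hat\cL$. The last identity is Dynkin's formula again. It applies because $\hat\cL\Psi=O(1+|Z|^{-1})$ and \eqref{eq:invZ} holds.

We use \eqref{eq:P} and \eqref{eq:M} as definitions for complex $\kappa$. By Lemma~\ref{lem:R}, they are holomorphic for fixed Schwartz data.

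\step{2}{Bounds on the extension} Let $\beta=\re\alpha$. Unmarked norms in the rest of the proof are $\|\cdot\|_{1-\beta}$. For $j\ge0$, Plancherel's theorem and integration in $Z$ give
\begin{equation}\label{eq:planch}
\big\||Z|^j\Lambda^l\sE\phi\big\|\le C|\phi|_{l-j/2-1/2+\beta/4}.
\end{equation}
Multiplication by $b$ is bounded on $H^{-1/2}$. It follows that
\[
\big\||Z|\cL_0\sE\phi\big\|+\|\Lambda^{-1/2}\cL_0\sE\phi\|+\|\Lambda^{1/2}\sE\phi\|\le C|\phi|_{\beta/4}.
\]
Since $\omega^{-1}\le\min(|Z|,\chi)$, we obtain $\|\omega^{-1}\chi\cL\sE\phi\|\le C|\phi|_{\beta/4}$.

The function $\Psi$ is supported in $|W|\le\frac12$. The terms of $\hat\cL\Psi$ in which $\rho$ is differentiated are bounded multiples of $\sE\psi$, $Z^{-1}\sE\psi$ and $Z\Lambda\sE\psi$. Thus \eqref{eq:planch} gives $\|\omega^{-1}\chi^{-2}\hat\cL\Psi\|\le C|\psi|_{\beta/4}$. Lemma~\ref{lem:R} now yields
\begin{equation}\label{eq:corr}
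\|\omega\chi\,\sR\cL\sE\phi\|\le C|\phi|_{\beta/4},\qquad
\|\omega\chi^{-2}\hat\sR\hat\cL\Psi\|\le C|\psi|_{\beta/4}.
\end{equation}

\step{3}{Conclusion} By \eqref{eq:P} and \eqref{eq:M},
\[
\int\psi\,\sA\phi\,dy=\int_\Omega|Z|^{1-\alpha}\,\cL\sE\phi\cdot\big(\Psi+\hat\sR\hat\cL\Psi\big).
\]
The term with $\Psi$ is at most $\|\Lambda^{-1/2}\cL_0\sE\phi\|\,\|\Lambda^{1/2}\Psi\|+C\|\sE\phi\|\,\|\Psi\|$. The other term is at most $\|\omega^{-1}\chi^2\cL\sE\phi\|\,\|\omega\chi^{-2}\hat\sR\hat\cL\Psi\|$. Both are bounded by $C|\phi|_{\beta/4}|\psi|_{\beta/4}$. Since $\Lambda^{-\alpha/4}$ is an isometry from $L^2$ onto $H^{\beta/4}$, this proves (1).

For (2) and (3), the weights $|Z|^{1-\beta}$ and $|Z|^{1-\alpha_0}$ differ by a small power of $|Z|$. On $|Z|\le13$ this power is absorbed by the factor $\omega$ in \eqref{eq:corr}. The explicit terms $\sE\phi$ and $\Psi$ are bounded by the $L^2$ norms of $\phi$ and $\psi$ for every weight $|Z|^\gamma$ with $\gamma$ near $1-\alpha_0$. So (2) follows from \eqref{eq:P}, and (3) follows from \eqref{eq:M} by duality. In each case we have a uniformly bounded family which is weakly holomorphic on a dense set, and such a family is holomorphic in norm.
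\end{proof}

The next lemma is where the random roots are used.

\begin{lemma}\label{lem:elliptic}
On a disk around $\kappa_0$, the operator $\sB_\kappa$ is invertible, with bounded holomorphic inverse.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:bounds} and the Lax--Milgram theorem, it is enough to prove that $-\langle\sA\phi,\phi\rangle\ge c|\phi|_{\alpha/4}^2$ for $\kappa=\kappa_0$ and real $\phi\in H^1$. Norms in this proof are those of $L^2(\R^\nu)$.

\step{1}{The energy} By the choice of $\lambda$ we have $k\|\phi\circ G\|^2\le\|\phi\|^2$. Hence
\begin{equation}\label{eq:energy}
-2\langle\sA\phi,\phi\rangle\ge\nn\big[k\|\phi\circ G-\phi\|^2\big]+\nn[1-k]\,\|\phi\|^2 .
\end{equation}
Keep only the excursions with $\tau\le\tau_0$ and $\sup|W-\theta|\le C_0\sqrt\tau$. By \eqref{eq:osc}, for large $C_0$ the second condition has conditional probability at least $\frac12$. For small $\tau_0$, these excursions have $k\ge\frac12$.

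Let $G^\theta_\tau$ be the time-$\tau$ flow of $b(\theta,\cdot)$. On the retained excursions $|G-G^\theta_\tau|\le C\tau^{3/2}$, and both maps are $C^1$-close to the identity. Interpolation between $L^2$ and $H^1$ gives $\|\phi\circ G-\phi\circ G_\tau^\theta\|\le C\tau^{3\alpha/8}|\phi|_{\alpha/4}$. So the first term in \eqref{eq:energy} is at least
\begin{equation}\label{eq:frozen}
c\int\rho(\theta)\int_0^{\tau_0}\|\phi\circ G^\theta_\tau-\phi\|^2\,\frac{d\tau\,d\theta}{\tau^{1+\alpha/2}}-C\tau_0^{\alpha/4}|\phi|_{\alpha/4}^2 .
\end{equation}

\step{2}{Composing flows} We argue as in \cite{Hor}. Choose $\nu$ disjoint closed intervals on which $\rho>0$, and take $\theta_i$ in the $i$th one. By Lemma~\ref{lem:span}, the map
\[
(\tau_1,\dots,\tau_\nu)\longmapsto G^{\theta_1}_{\tau_1}\circ\dots\circ G^{\theta_\nu}_{\tau_\nu}(y)
\]
is a uniformly bi-Lipschitz parametrization of a neighborhood of $y$ by a small cube centered at $0$. Apply the triangle inequality and integrate out all but one of the $\tau_i$. Negative times give comparable norms, by a change of variables. We obtain
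\[
\iint_{|y-y'|<c}\frac{|\phi(y)-\phi(y')|^2}{|y-y'|^{\nu+\alpha/2}}\,dy\,dy'
\le C\sum_i\int_0^{\tau_0}\|\phi\circ G^{\theta_i}_\tau-\phi\|^2\frac{d\tau}{\tau^{1+\alpha/2}}+C(\tau_0)\|\phi\|^2 ,
\]
where the first constant on the right does not depend on $\tau_0$. Up to a multiple of $\|\phi\|^2$, the left side controls $|\phi|_{\alpha/4}^2$.

Average over the $\theta_i$, and take $\tau_0$ small in \eqref{eq:frozen}. This gives $-\langle\sA\phi,\phi\rangle\ge c|\phi|^2_{\alpha/4}-C\|\phi\|^2$. The last term of \eqref{eq:energy} gives $-\langle\sA\phi,\phi\rangle\ge c\|\phi\|^2$. A convex combination of the two bounds proves the claim.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:step}}

Fix base points $a=(a_j)\in (B(-10,2)\cap\Hp)^n$, and let $\Theta(t)=\Pb[T>t]$. Extend $f_0$ and $f_1$ by zero outside $\cX'$. For $l=0,1$, set
\[
g_l=\big(\lambda\chi^{-2}\Theta(t)-\Theta'(t)\big)\,f_l\big((a_j+q(a_j))_j,W,O\big)\prod_jr_j(q)^{i\xi_j}\;\mathbf 1_{\{|q|\le2r_0,\ 0\le t\le3T_0\}}.
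\]
Take $|q|\le r_0$. For real $\kappa$, the Markov property at $\zeta$ and the compensation formula identify the expectation in the proposition, at the state with $z_j=a_j+q(a_j)$. It is $\prod_jr_j(q)^{-i\xi_j}$ times the average over $t\in[0,T_0]$ of
\[
\sR g_0+\sP\,\sV\,\sM g_1 .
\]
By \eqref{eq:AV} and density, $\sV=\Lambda^{-\alpha/4}(-\sB_\kappa)^{-1}\Lambda^{-\alpha/4}$ on $L^2$. The displayed function therefore equals
\begin{equation}\label{eq:factor}
\sR g_0+\big(\sP\Lambda^{-\alpha/4}\big)(-\sB_\kappa)^{-1}\big(\Lambda^{-\alpha/4}\sM g_1\big).
\end{equation}
Passing from smooth to measurable data is harmless here. For real $\kappa$ the operators are positive kernels, and given the path of $(Z,O)$ they act on $y$ by diffeomorphisms whose Jacobians are dominated by the killing.

Apply Lemma~\ref{lem:R} with $p=1$, together with Lemmas~\ref{lem:bounds} and~\ref{lem:elliptic}. They show that \eqref{eq:factor} is holomorphic on a disk independent of $a$. Its $\|\cdot\|_{1-\alpha_0}$ norm on $\{|W|\le\frac12,\ |Z|\le13\}$ is at most $C\sum_l\|\chi^2g_l\|_{1-\alpha_0}$.

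For fixed $|q|\le2r_0$, the map $a\mapsto(a_j+q(a_j))_j$ is a diffeomorphism whose Jacobian is bounded above and below. Its image contains $(B(-10,1)\cap\Hp)^n$. Given $z$ and $|q|\le r_0$, it thus determines base points $a$. We define the extension at $z$ by averaging $\prod_jr_j(q)^{-i\xi_j}$ times \eqref{eq:factor} over $t\in[0,T_0]$ and $|q|\le r_0$. Square the preceding norm bound and integrate it over $a$. Changing variables on both sides gives the required $L^2$ bound. \qed

\section{Completion of the proofs}\label{sec:end}

We prove the following quantitative form of Theorem~\ref{thm:main}.

\begin{proposition}\label{prop:quant}
There is a disk around $\kappa_0$ on which, for every state $x$ with $U$ simply connected, $\kappa\mapsto\mu_\kappa(x)$ extends to a holomorphic $\ell^1$-valued function with norm at most $Ce^{CD(x)}$.
\end{proposition}

\subsection{Two lemmas}

\begin{lemma}\label{lem:bernstein}
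Let $f_m$, $m\ge m_0$, be holomorphic on a disk centered at $\kappa_0$. Suppose that $|f_m|\le e^{Cm}$ on the disk and that $|f_m-f|\le Ce^{-cm}$ on its real diameter. Then $f$ extends holomorphically to a smaller concentric disk, where it is bounded by $C'e^{Cm_0}$. The smaller disk and $C'$ depend only on $c$, $C$ and the original disk.
\end{lemma}

\begin{proof}
Apply the two-constants theorem to $f_{m+1}-f_m$ in each half-disk. Near $\kappa_0$ the harmonic measure of the diameter is close to one. So $|f_{m+1}-f_m|\le C'e^{-cm/2}$ there, and the differences are summable.
\end{proof}

\begin{lemma}\label{lem:chart}
Every state with $U$ simply connected is conformally or anticonformally equivalent to one in $\Hp$ with
\[
W=0,\qquad O\in[-10,0],\qquad K(z)\subset\overline{B(-10,\tfrac12)},\qquad \diam K(z)\ge\tfrac25 .
\]
Moreover, $\cX'$ has a finite measurable partition such that each piece is sent into $\cX$ by one M\"obius or anti-M\"obius automorphism of $\Hp$. Composition with these maps is bounded from $L^2(\cX)$ to $L^2(\cX')$.
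\end{lemma}

\begin{proof}
Send $W$ to $\infty$. Translate and scale so that $K(z)$ has diameter $1$ and lies in the closed unit disk. After a reflection, $O\in[0,\infty]$. Now apply $z\mapsto-210/(z+21)$. This proves the first claim.

The construction also applies on the closure of $\cX'$, where marked points may coincide or be real. The conditions defining $\cX$ hold with room to spare, so the same map works on a neighborhood. It has no pole near $K(z)\cup\{W,O\}$. So it has bounded Jacobian and changes $|Z|$ by a bounded factor. Compactness gives the finite partition.
\end{proof}

Such a map may send $J$ to the unbounded arc. We then replace $J$ by the bounded arc, and replace $F(I,N)$ by $F(I^c,N)$. We refine the partition so that this choice is constant on each piece.

\subsection{Proof of Proposition~\ref{prop:quant}}

We use induction on $n$. The case $n=1$ is Lemma~\ref{lem:sle}(4), together with \eqref{eq:ssw}. Let $n\ge2$. It suffices to extend $u_\kappa(x,F)$ for $|F|\le1$, with the disk and the bound uniform in $F$. Indeed, finitely supported $F$ then give the $\ell^1$ bound, and a bounded $\ell^1$-valued function with holomorphic coordinates is holomorphic.

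\step{1}{The chain} Let $\mathcal F$ be the class of holomorphic $\ell^\infty$-valued families $F_\kappa$ such that $|F_\kappa|\le1$ when $I\in\{\emptyset,[n]\}$, and $|F_\kappa|\le1+\sup_{j,\kappa}|w_j^{-1}|$ otherwise. This class is stable under \eqref{eq:Fprime} and under $I\mapsto I^c$.

Follow each step by the change of chart in Lemma~\ref{lem:chart}. This defines a Markov chain on $\cX\times\mathcal F$. Let $\sK_\kappa$ be its transition operator, including the phase $e^{-i\xi\cdot\Delta}$. By \eqref{eq:markov}, $u_\kappa=\sK_\kappa^mu_\kappa$ for real $\kappa$. By Proposition~\ref{prop:step} and Lemma~\ref{lem:chart}, $\sK_\kappa$ preserves holomorphy on a fixed disk. It multiplies the norm $\sup_F\|f(\cdot,F)\|_{L^2(\cX)}$ by at most a constant.

\step{2}{The points move apart} Throughout a step, $\max_{i\ne j}|z_i-\overline{z_j}|\ge\frac12\diam K(z)\ge c$. By \eqref{eq:loewner}, $\sum_{i<j}\log h_{ij}$ decreases at rate at least $c$, and each summand decreases at rate at most $C$. Changes of chart preserve the $h_{ij}$.

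Apply Lemma~\ref{lem:progress} to successive steps. We obtain constants $c_1$ and $C_1$ such that, for any fixed small $c_2>0$, the following holds. If the initial state has $D+2\le c_2m$, then outside probability $Ce^{-cm}$ the state after $m$ steps satisfies
\begin{equation}\label{eq:good}
D\le C_1m,\qquad \log H\le c_2m,\qquad \text{hyperbolic diameter}\ge c_1m .
\end{equation}
We take $c_2$ so small that the error in Proposition~\ref{prop:split} is at most $Ce^{-cm}$ under \eqref{eq:good}.

\step{3}{The approximation} If $x$ satisfies \eqref{eq:good} and $Z\neq0$, take $S$ from Proposition~\ref{prop:split} and put
\[
v_m(x,F)=\int F\,d\big(\mu_\kappa(x_S)\otimes\mu_\kappa(x_{S^c})\big).
\]
Otherwise put $v_m=0$. By the induction hypothesis, $v_m$ is holomorphic and bounded by $e^{Cm}$ on a fixed disk. By Step 1, $\sK_\kappa^mv_m$ is holomorphic with $L^2(\cX)$ norm at most $e^{Cm}$. By Step 2, for real $\kappa$ and initial states with $D+2\le c_2m$,
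\begin{equation}\label{eq:approx}
|u_\kappa-\sK_\kappa^mv_m|\le Ce^{-cm}.
\end{equation}

\step{4}{From $L^2$ to a single state} Normalize the given state $x$ as in Lemma~\ref{lem:chart}, and write $D=D(x)$. We have
\[
|z_i-\overline{z_j}|^2=4\im z_i\im z_j\,(1+h_{ij}^{-1}).
\]
The left side is at least $c$ for some pair, and all hyperbolic distances are at most $D+C$. It follows that $\ell_j\ge ce^{-CD}$ for all $j$.

Let $m\ge m_0=C(1+D)$, with $C$ large, and let $\mathcal B$ be the Euclidean ball of radius $e^{-m}$ around $x$ in $\cX$. We claim that for real $\kappa$ and $x'\in\mathcal B$,
\begin{equation}\label{eq:smear}
\|\mu_\kappa(x)-\mu_\kappa(x')\|\le Ce^{-cm}.
\end{equation}
If $|Z|\ge e^{-m/2}$, an affine map within $Ce^{-m/2}$ of the identity on $B(0,13)$ matches the endpoints of the two arcs. Then Proposition~\ref{prop:holder} applies. If $|Z|<e^{-m/2}$, both arcs have harmonic measure at most $Ce^{-m/2}$ from every marked point. By Lemmas~\ref{lem:sle}(1) and~\ref{lem:cle}(2), we may then replace both arcs by trivial ones, and Proposition~\ref{prop:holder} applies again. This proves \eqref{eq:smear}.

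Let $f_m(\kappa)$ be the Lebesgue average of $\sK_\kappa^mv_m(\cdot,F)$ over $\mathcal B$. Since $|Z|^{\alpha_0-1}$ is locally integrable, this average is a functional of norm at most $e^{Cm}$ on $L^2(\cX)$. Thus $f_m$ is holomorphic with $|f_m|\le e^{Cm}$. By \eqref{eq:approx} and \eqref{eq:smear}, $|f_m-u_\kappa(x,F)|\le Ce^{-cm}$ for real $\kappa$. Lemma~\ref{lem:bernstein} completes the induction. \qed

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Proposition~\ref{prop:quant} with $J$ trivial, and multiply by $\prod_j\CR(z_j;U)^{i\xi_j}$. The point $\kappa_0\in(8/3,8)$ was arbitrary.
\end{proof}

\subsection{The whole plane}

\begin{proof}[Proof of Theorem~\ref{thm:plane}]
Constants may now depend on the marked points. Assume that $z_1=0$ and $|F|\le1$, and let $\Phi_m$ be \eqref{eq:Phi} in $B(0,e^m)$. In this domain $D\le2m+C$. By Proposition~\ref{prop:quant}, $\Phi_m$ is holomorphic and bounded by $e^{Cm}$ on a fixed disk. By \cite[Appendix A]{MWW}, $\Phi_m\to\Phi$ for real $\kappa$. We repeat the coupling used there in order to obtain a rate which is uniform in $\kappa$.

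Consider the ensembles in $B(0,e^m)$ and in $B(0,e^{m'})$, where $m'\ge m$. In each of them, $-\log\CR(0;A_1^k)$ is a renewal process with steps distributed as $Y$. The density of $Y$ is uniformly bounded below on an interval, and $Y$ has uniformly exponential tails. So the usual coupling of renewal processes \cite{Lin} has uniform constants. Outside probability $Ce^{-cm}$, it produces a loop in each ensemble such that the two loops have the same conformal radius $r\ge e^{m/2}$.

Inside these loops are fresh ensembles. Map both interiors to $B(0,r)$, fixing $0$ and with derivative $1$ there. By the Koebe estimates, the marked points move by $O(1/r)$, and the derivatives at these points are $1+O(1/r)$. The earlier loops affect only $N_{[n]}$. Proposition~\ref{prop:holder} now gives $|\Phi_m-\Phi_{m'}|\le Ce^{-cm}$. Let $m'\to\infty$ and apply Lemma~\ref{lem:bernstein}.
\end{proof}

\end{document}
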